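\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[noadjust]{cite}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\DeclareMathOperator{\pcsp}{PCSP}
\DeclareMathOperator{\csp}{CSP}
\DeclareMathOperator{\pol}{Pol}
\DeclareMathOperator{\im}{Im}
\newcommand{\rel}[1]{\mathbf{#1}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Mscr}{\mathscr{M}}
\newcommand{\Zscr}{\mathscr{Z}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\at}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{A Dichotomy for Promise CSPs without Large Disjunctions}
\author{Claude}
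\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nakajima and \v{Z}ivn\'y~[LICS'23] classified the promise constraint
satisfaction problems whose strong relations are symmetric and whose weak
relations are functional, under two conditions that force all polymorphisms to
be additive. We prove a dichotomy that needs neither symmetry nor additivity:
if the polymorphisms of a finite template cannot compute arbitrarily large
disjunctions, then the problem is NP-hard or it reduces to coset constraints
over a finite nilpotent group, and is thus solvable in polynomial time. This
settles the complexity of all templates whose polymorphisms have bounded degree
over a finite Abelian group, and of all templates in which one pairwise
connected relation is relaxed to a functional one, whatever the other relations
are.
\end{abstract}

\section{Introduction}

\paragraph*{Promise Constraint Satisfaction}
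In a promise constraint satisfaction problem (PCSP) every constraint has a
strong and a weak form, and the task is to tell the instances that can be
satisfied strongly from those that cannot even be satisfied
weakly~\cite{AGH17,BG21}. The available constraints are fixed by a
\emph{template}, a pair $(\rel A,\rel B)$ of finite relational structures. When
the two forms coincide, every such problem is in P or is NP-complete, by the
theorem of Bulatov~\cite{Bulatov17} and Zhuk~\cite{Zhuk20}. Whether a dichotomy
also holds with promises is the central open question of the area.

The complexity of a PCSP is determined by its \emph{polymorphisms}, the
homomorphisms $\rel A^n\to\rel B$~\cite{BG21,BBKO21}. These cannot be composed,
so there is no general way of building well-structured polymorphisms out of
given ones. Accordingly, the known classifications, such as the one for
symmetric Boolean templates~\cite{BG21,FKOS19}, typically rest on a fairly
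explicit description of the polymorphisms that can occur.

\paragraph*{Relatives of Linear Equations}
Over arbitrary finite domains, much of the progress concerns problems that
resemble linear equations. Call a relation \emph{functional} if no two of its
tuples differ in exactly one position. Nakajima and \v{Z}ivn\'y~\cite{NZ}
proved a dichotomy for symmetric $\rel A$ and functional $\rel B$ under two
conditions, called additivity and dependency. They verified these conditions
when $\rel A$ has a connected relation of arity $3$ or $4$, or a relation of
arity at least $3$ and diameter at most $1$. Promise systems of equations were
classified over monoids by Larrauri and \v{Z}ivn\'y~\cite{LZ24}, over monoids
with additional relations by Larrauri, Mottet, and \v{Z}ivn\'y~\cite{LMZ25},
and over magmas with an identity and algebras in congruence modular varieties
by Jamesson~\cite{Jamesson26}.

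These proofs decompose a polymorphism into independent contributions of its
coordinates, and their tractable cases are solved by the algorithm
BLP+AIP~\cite{BGWZ20}. Both features are lost for polymorphisms that are
quadratic rather than linear. Such polymorphisms appear as soon as a functional
relation is allowed to be non-symmetric and of large arity, and the complexity
of these templates was left open.

\paragraph*{Main Result}
We replace the explicit description of polymorphisms by a single forbidden
pattern. A function \emph{computes $\OR_L$} if there are an input and $L$
modifications of it, on disjoint sets of coordinates, such that performing any
non-empty set of the modifications changes the value. A template is
\emph{OR-free} if, for some $L$, none of its polymorphisms computes $\OR_L$.

\begin{theorem}[Informal statement]\label{thm:informal}
The PCSP of a finite OR-free template is NP-hard, or it is solved in polynomial
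time by reading its constraints as coset constraints over a finite nilpotent
group.
\end{theorem}

The hypothesis holds whenever the polymorphisms are polynomials of bounded
degree modulo an integer, prime or not. It can also be enforced by one
relation. For instance, suppose that $\rel A$ has domain $\ZZ_5$ and contains
the relation
\[
\{(a,a+d,a+2d,a+3d)\mid a\in\ZZ_5,\ d\in\{0,1\}\},
\]
and that the weak form of this relation is functional, on a domain of any size.
Then the template is OR-free regardless of its other relations.

Non-Abelian groups cannot be avoided in Theorem~\ref{thm:informal}, and
BLP+AIP does not solve all the tractable cases. Most of the proof is spent on
finding the group, since neither $\rel A$ nor $\rel B$ comes with any algebraic
structure.

The dichotomy question for all PCSPs remains open. Horn-SAT, $2$-SAT, and
$1$-in-$3$ versus Not-All-Equal are not OR-free. In particular, our theorem
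covers the finite templates of~\cite{LZ24,LMZ25} that are built on groups, but
not all those built on monoids.

\paragraph*{Other Related Work}
Feder and Vardi~\cite{FV98} showed that coset constraints over any finite group
are tractable. Lichter and Pago~\cite{LP25} and Zhuk~\cite{Zhuk25} showed that
for non-Abelian groups they defeat several affine relaxations. We characterise
the tractable cases by \emph{Catalan} identities, which Brakensiek, Guruswami,
Jansen, Lagerkvist, and Wahlstr\"om~\cite{BGJLW25} introduced in the study of
non-redundancy. There they are derived by composing a Mal'tsev operation with
itself, which is not possible for polymorphisms of a PCSP.

Our notion of computing $\OR_L$ is modelled on the representations of OR by
polynomials modulo composite numbers studied by Barrington, Beigel, and
Rudich~\cite{BBR94}. A different, analytic approach to polymorphisms of Boolean
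templates is developed by Banakh and Michno~\cite{BM26}.

\section{Background}\label{sec:background}

We write $[n]=\{1,\dots,n\}$. Functions $f\colon A^K\to B$ have their variables
indexed by a finite non-empty set $K$. For $\sigma\colon K\to K'$, the
\emph{minor} $f^\sigma\colon A^{K'}\to B$ is given by
$f^\sigma(x)=f(x\circ\sigma)$.

\paragraph*{Templates and Polymorphisms}
All structures have a finite non-empty domain and finitely many relations. We
write $A$ for the domain of $\rel A$, $R(\rel A)$ for its relation named $R$,
and $\rel A\to\rel B$ if there is a homomorphism. A \emph{template} is a pair
with $\rel A\to\rel B$. The problem $\pcsp(\rel A,\rel B)$ asks to distinguish
inputs $\rel X$ with $\rel X\to\rel A$ from those with $\rel X\not\to\rel B$.
Its search version asks for a homomorphism $\rel X\to\rel B$ when
$\rel X\to\rel A$. We put $\csp(\rel C)=\pcsp(\rel C,\rel C)$. The set
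$\pol(\rel A,\rel B)$ of polymorphisms is closed under minors.

\paragraph*{Cosets and Catalan Families}
A \emph{coset structure} over a group $G$ has domain $G$, and each of its
relations is empty or a coset of a subgroup of a power of $G$. Equivalently,
its relations are closed under $xy^{-1}z$.

\begin{theorem}[\cite{FV98}]\label{thm:FV}
For every coset structure $\rel C$ over a finite group, $\csp(\rel C)$ is
solvable in polynomial time.
\end{theorem}

Since singletons are cosets, the same holds for the search version. A
\emph{Catalan family} is a sequence of functions $c_n$ on $A^n$, one for each
odd $n$, such that
\[
c_n(x_1,\dots,x_n)=c_{n-2}(x_1,\dots,x_{i-1},x_{i+2},\dots,x_n)
\qquad\text{whenever }x_i=x_{i+1}.
\]
The basic example is the alternating product $x_1x_2^{-1}x_3\cdots x_n$ in a
group.

\paragraph*{Computing Disjunctions}
Let $f\colon A^K\to B$, let $x,y\in A^K$, and let $E_1,\dots,E_M\subseteq K$ be
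pairwise disjoint. For $D\subseteq[M]$, let $h(D)$ be the value of $f$ on the
tuple that agrees with $y$ on $\bigcup_{i\in D}E_i$ and with $x$ elsewhere. We
call $h$ a \emph{switching function} of $f$ on $[M]$. The function $f$
\emph{computes $\OR_L$} if it has a switching function $h$ on $[L]$ with
$h(D)\neq h(\emptyset)$ for all $D\ne\emptyset$. Otherwise $f$ is
\emph{$\OR_L$-free}. Taking minors and fixing some variables to constants both
preserve $\OR_L$-freeness. A template is \emph{OR-free} if there is an $L$ such
that all its polymorphisms are $\OR_L$-free.

\paragraph*{Ramsey Theory}
Besides Ramsey's theorem we use two classical results, both with computable
bounds; see~\cite{GRS90}. The \emph{finite unions theorem} says that for all
$L,s$ and all large $M$, every $s$-colouring of the non-empty subsets of $[M]$
admits $L$ pairwise disjoint non-empty sets all of whose non-empty unions have
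the same colour. The \emph{Hales--Jewett theorem} says that for every finite
set $\Sigma$, every $s$, and all large $L$, every $s$-colouring of $\Sigma^L$
admits a non-empty $D\subseteq[L]$ and a word on $[L]\setminus D$ whose
$|\Sigma|$ extensions that are constant on $D$ have the same colour.

\section{The Dichotomy and Its Consequences}\label{sec:main}

The precise form of Theorem~\ref{thm:informal} is as follows.

\begin{theorem}\label{thm:main}
Let $(\rel A,\rel B)$ be an OR-free template. If there is a coset structure
$\rel C$ over a finite nilpotent group with $\rel A\to\rel C\to\rel B$, then
$\pcsp(\rel A,\rel B)$ and its search version are solvable in polynomial time.
Otherwise $\pcsp(\rel A,\rel B)$ is NP-hard. The first case occurs if, and only
if, $\pol(\rel A,\rel B)$ contains a Catalan family.
\end{theorem}

The proof goes as follows. In an OR-free template, every minor of small arity
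of a polymorphism can be obtained by merging all but a bounded set of
coordinates into one prescribed variable. If every polymorphism has a minor for
which few such sets are disjoint, then the problem is NP-hard
(Section~\ref{sec:hardness}). Otherwise we pass to a limit in which these sets
can be moved away from any given coordinates. Their disjoint unions then give
rise to a group, whose multiplication substitutes for composition and produces
a Catalan family (Section~\ref{sec:tractability}). A pumping argument shows
that such a family factors through a finite nilpotent group
(Section~\ref{sec:structure}).

A relation $R\subseteq A^r$ with $r\ge2$ is \emph{pairwise connected} if, for
all $i\ne j$, the bipartite graph on two copies of $A$ with edges
$\{(t_i,t_j)\mid t\in R\}$ is connected. A function into an Abelian group has
\emph{degree at most $d$} if it is a sum of functions that each depend on at
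most $d$ variables. In Appendix~\ref{app:sources} we show that the templates in
the next statement are OR-free.

\begin{corollary}\label{cor:classes}
The conclusion of Theorem~\ref{thm:main} holds for every template
$(\rel A,\rel B)$ that satisfies one of the following conditions.
\begin{itemize}
\item[(1)] $B$ is a subset of a finite Abelian group, and the polymorphisms
have bounded degree.
\item[(2)] For some symbol $R$, the relation $R(\rel A)$ is pairwise connected
and $R(\rel B)$ is functional.
\end{itemize}
\end{corollary}

A non-empty symmetric relation of arity at least $3$ that is connected as a
hypergraph on $A$ is pairwise connected, because its binary projection is a
connected graph with a closed walk of length $3$. Hence (2) extends the P
versus NP-hard dichotomies of~\cite{NZ} for connected relations to all arities
and diameters. It also drops symmetry, and it places no condition on the other
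relations. The graph of a group operation is pairwise connected and functional,
so (2) includes the dichotomy of~\cite{LMZ25} for finite groups with additional
relations. In contrast to those cases, Appendix~\ref{app:example} gives a
tractable template satisfying (2) that BLP+AIP does not solve.

Several tractability conditions for general PCSPs are
undecidable~\cite{Larrauri25}. For OR-free templates the situation is better.

\begin{corollary}\label{cor:decidable}
There is an algorithm that, given an OR-free template, decides which case of
Theorem~\ref{thm:main} applies.
\end{corollary}

Throughout Sections~\ref{sec:structure}--\ref{sec:tractability} we fix a
template $(\rel A,\rel B)$ and a number $L$ such that all its polymorphisms are
$\OR_L$-free.

\section{The Structure of OR-Free Functions}\label{sec:structure}

We first show that several switching functions return to their initial values
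at the same time.

\begin{lemma}\label{lem:return}
For every $s$ there is a number $M(s)$ with the following property. If
$M\ge M(s)$ and $h_1,\dots,h_s$ are switching functions on $[M]$ of
$\OR_L$-free functions, then there is a non-empty $D\subseteq[M]$ such that
$h_i(D)=h_i(\emptyset)$ for all $i\in[s]$.
\end{lemma}
\begin{proof}
Suppose not, and colour each non-empty $D$ by an index $i$ with
$h_i(D)\ne h_i(\emptyset)$. If $M$ is large, the finite unions theorem gives
disjoint sets $D_1,\dots,D_L$ whose non-empty unions all have the same colour
$i$. Then $S\mapsto h_i(\bigcup_{j\in S}D_j)$ is a switching function of the
same function as $h_i$, and it witnesses that this function computes $\OR_L$.
\end{proof}

We next consider words over the alphabet $A^2$, and call the letters $(b,b)$
\emph{trivial}. A \emph{pair family} is a map $c\colon(A^2)^*\times A\to B$
such that
\begin{itemize}
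\item for each $n\ge0$, the restriction of $c$ to words of length $n$ is a
polymorphism of arity $2n+1$, and
\item deleting a trivial letter from $w$ does not change $c(w,a)$.
\end{itemize}
Its \emph{syntactic monoid} $\Gamma$ is the quotient of $(A^2)^*$ that
identifies $w$ and $w'$ when $c(uwv,a)=c(uw'v,a)$ for all $u,v,a$. We write
$t(a,b)\in\Gamma$ for the class of the letter $(a,b)$, and
$\varphi_a\colon\Gamma\to B$ for the map induced by $c(\cdot,a)$. Note that
$t(b,b)=1$. The finiteness argument below follows the block pumping argument of
Ehrenfeucht, Parikh, and Rozenberg~\cite{EPR81}.

\begin{lemma}\label{lem:syntactic}
The syntactic monoid of a pair family is a finite nilpotent group.
\end{lemma}
\begin{proof}
Consider the functions $w\mapsto c(uwv,a)$ for all $u,v,a$. Deleting a letter
has the same effect as switching it to a trivial one. By
Lemma~\ref{lem:return}, for any two of these functions and any word of length
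at least $M(2)$, we can delete a non-empty set of letters without changing
either value. By induction on the length, two of these functions that agree on
all words shorter than $M(2)$ are equal. So there are finitely many of them,
and $\Gamma$ is finite.

Let $w$ represent an idempotent of $\Gamma$, and fix $u,v,a$. Between $u$ and
$v$ place $L$ blocks of trivial letters, each of which can be switched to $w$.
By $\OR_L$-freeness, $c(uw^jv,a)=c(uv,a)$ for some $j\ge1$, and hence
$c(uwv,a)=c(uv,a)$. Thus $1$ is the only idempotent of the finite monoid
$\Gamma$, which is therefore a group.

Let $H$ be the normal closure of $t(a,b)$. We claim that every left-normed
commutator $[t_1,\dots,t_L]$ of conjugates of $t(a,b)$ equals $1$. Represent
the commutator by a word $w$ in which every occurrence of $t_i^{\pm1}$ is
spelled $u_i\,(a,b)^e\,\bar u_i$, where $e\ge1$ and $u_i,\bar u_i$ represent
mutually inverse elements. Let the $i$th switch replace the displayed letters
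$(a,b)$ by $(a,a)$ in all these occurrences. This replaces $t_i$ by $1$, so
every non-empty set of switches turns $w$ into a word that represents $1$. If
$w$ did not represent $1$, then in a context $u,v,a$ that distinguishes $w$
from the empty word a polymorphism would compute $\OR_L$. This proves the
claim. The $L$th term of the lower central series of $H$ is normally generated
by these commutators, so $H$ is nilpotent. Finally, $\Gamma$ is the product of
these normal subgroups over all $(a,b)$, and is nilpotent by Fitting's theorem.
\end{proof}

\begin{lemma}\label{lem:sandwich}
If $\pol(\rel A,\rel B)$ contains a Catalan family, then
$\rel A\to\rel C\to\rel B$ for a coset structure $\rel C$ over a finite
nilpotent group.
\end{lemma}
\begin{proof}
Grouping the arguments of $c_n$ as $(x_1,x_2)\cdots(x_{n-2},x_{n-1})$ followed
by $x_n$ gives a pair family $c$. Let $\Gamma$ be its syntactic group. The
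Catalan identities give $t(a,b)t(b,b')=t(a,b')$. Fix $a_0\in A$ and put
$h(a)=t(a,a_0)$, so that $t(a,b)=h(a)h(b)^{-1}$. As
$c(w,a)=c(w\,(a,a_0),a_0)$, we obtain
\begin{equation}\label{eq:factor}
c_n(x_1,\dots,x_n)=\varphi_{a_0}\bigl(h(x_1)h(x_2)^{-1}\cdots h(x_n)\bigr).
\end{equation}
Let $\rel C$ have domain $\Gamma$, and let $R(\rel C)$ consist of all
alternating products of odd length of tuples from $h(R(\rel A))$. This is a
coset structure, and $h$ is a homomorphism $\rel A\to\rel C$. Since each $c_n$
is a polymorphism, \eqref{eq:factor} shows that $\varphi_{a_0}$ is a
homomorphism $\rel C\to\rel B$.
\end{proof}

\section{Hardness}\label{sec:hardness}

\paragraph*{Selection Functions}
A \emph{bounded selection function} on a set $\Mscr$ of polymorphisms assigns
to each $f\in\Mscr$ a set $\Ical(f)$ of its coordinates, of size bounded
independently of $f$, so that $\pi(\Ical(f))\cap\Ical(f^\pi)\ne\emptyset$
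whenever $f,f^\pi\in\Mscr$. We use the following criterion of Barto, Bul\'in,
Krokhin, and Opr\v{s}al, in the form given in~\cite{NZ,LMZ25}.

\begin{theorem}[\cite{BBKO21}]\label{thm:selection}
If $\pol(\rel A,\rel B)$ is a union of finitely many sets, each with a bounded
selection function, then $\pcsp(\rel A,\rel B)$ is NP-hard.
\end{theorem}

\paragraph*{Supports}
Let $f\colon A^N\to B$, $g\colon A^K\to B$, and $k\in K$. A set $S\subseteq N$
is a \emph{$(g,k)$-support} of $f$ if $f^\sigma=g$ for some
$\sigma\colon N\to K$ that takes the value $k$ everywhere outside $S$. Thus $f$
has a $(g,k)$-support exactly when $g$ is a minor of $f$. The next lemma has a
counterpart for additive templates in~\cite{NZ}.

\begin{lemma}\label{lem:small}
Every $(g,k)$-support of a polymorphism contains a $(g,k)$-support of size less
than $M(|A|^{|K|})$.
\end{lemma}
\begin{proof}
Let $S$ be a support of size at least $M(|A|^{|K|})$, witnessed by $\sigma$.
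For $x\in A^K$ and $D\subseteq S$, let $h_x(D)$ be the value of the
polymorphism on $x\circ\sigma$ with the entries in $D$ replaced by $x_k$.
Lemma~\ref{lem:return} gives a non-empty $D$ with $h_x(D)=g(x)$ for all $x$. So
$S\setminus D$ is a support, and we can repeat.
\end{proof}

A polymorphism $f$ is \emph{$m$-spread} if for every $j\le m$, every $j$-ary
minor $g$ of $f$, and every $k\in[j]$, there are $m+1$ pairwise disjoint
$(g,k)$-supports of $f$. Here the empty set may be used repeatedly. If there is
no such polymorphism, we select a maximal disjoint family of small sets, a
device also used in~\cite{FKOS19,BWZ21}.

\begin{proposition}\label{prop:hard}
If for some $m$ there is no $m$-spread polymorphism, then
$\pcsp(\rel A,\rel B)$ is NP-hard.
\end{proposition}
\begin{proof}
For $j\le m$, $g\colon A^j\to B$, and $k\in[j]$, let $\Mscr_{g,k}$ consist of
the polymorphisms that have a $(g,k)$-support but do not have $m+1$ pairwise
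disjoint ones. These finitely many sets cover $\pol(\rel A,\rel B)$.

For $f\in\Mscr_{g,k}$, take a maximal family of pairwise disjoint
$(g,k)$-supports of size less than $M(|A|^j)$, and let $\Ical(f)$ be its union.
Then $|\Ical(f)|\le mM(|A|^j)$. No support of $f$ is empty, so by
Lemma~\ref{lem:small} the set $\Ical(f)$ contains a support and meets every
support. Suppose that $f^\pi\in\Mscr_{g,k}$ as well, and let
$S\subseteq\Ical(f^\pi)$ be a support of $f^\pi$. Then $\pi^{-1}(S)$ is a
support of $f$, and so it meets $\Ical(f)$. Hence $\Ical$ is a bounded
selection function, and Theorem~\ref{thm:selection} applies.
\end{proof}

\section{Tractability}\label{sec:tractability}

This section proves the following equivalence.

\begin{proposition}\label{prop:equivalence}
The following are equivalent.
\begin{itemize}
\item[(1)] There is an $m$-spread polymorphism for every $m$.
\item[(2)] $\pol(\rel A,\rel B)$ contains a Catalan family.
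\item[(3)] $\rel A\to\rel C\to\rel B$ for a coset structure $\rel C$ over a
finite nilpotent group.
\end{itemize}
\end{proposition}

The main implication is from (1) to (2). We assume (1) and proceed in three
steps.

\paragraph*{A Group in the Limit}
The first step represents polymorphisms by functions into a group $Z$. Such
functions can be multiplied. To turn one of them back into a polymorphism we
have to distinguish one of its variables, and property (c) below says that any
variable will do.

\begin{lemma}\label{lem:limit}
There are a group $Z$, a set $\Theta$ of maps $Z\to B$ that separates the
points of $Z$, maps $\theta_a\in\Theta$ for $a\in A$, and for each finite
non-empty set $K$ a group $\Zscr_K$ of functions $A^K\to Z$ under pointwise
multiplication, with the following properties. Here, for $z\in\Zscr_K$ and
$k\in K$, we write $z\at{k}$ for the function $x\mapsto\theta_{x_k}(z(x))$.
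\begin{itemize}
\item[(a)] If $z\in\Zscr_K$ and $\sigma\colon K\to K'$, then
$z^\sigma\in\Zscr_{K'}$.
\item[(b)] Each $z\at{k}$ is a polymorphism.
\item[(c)] For all $z\in\Zscr_K$ and $k,k'\in K$ there is $z'\in\Zscr_K$ with
$z'\at{k'}=z\at{k}$.
\item[(d)] For all $z\in\Zscr_K$ and $\theta\in\Theta$, the function
$\theta\circ z$ is $\OR_L$-free.
\item[(e)] $\Zscr_K$ is compact in the coarsest topology in which all maps
$z\mapsto\theta(z(x))$ to the discrete set $B$ are continuous.
\end{itemize}
\end{lemma}
\begin{proof}
Let $f_m\colon A^{N_m}\to B$ be $m$-spread. Fix a non-principal ultrafilter
$\Wcal$ on $\NN$, to which ``almost all $m$'' refers, and let $N$ be the
ultraproduct of the sets $N_m$. Let $\Pi_K$ be the set of maps from finite
subsets of $N$ to $K$. Finitely many distinct points of $N$ are represented by
distinct points of $N_m$ for almost all $m$. For $a\in A$ and $u\in\Pi_A$,
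evaluate $f_m$ on the tuple that is given by $u$ on the representatives of the
domain of $u$ and equals $a$ elsewhere. Let $f(a,u)$ be the value obtained for
almost all $m$. Extending $u$ by the value $a$ does not change $f(a,u)$. We
record three properties.
\begin{itemize}
\item[(i)] For $k\in K$ and $u\in\Pi_K$, the function
$f[k,u]\colon x\mapsto f(x_k,x\circ u)$ on $A^K$ is a minor of $f_m$ for almost
all $m$. In particular, it is a polymorphism.
\item[(ii)] For $a\in A$ and finite $J\subseteq N$, the function
$u\mapsto f(a,u)$ on $A^J$ is $\OR_L$-free.
\item[(iii)] For $k,k'\in K$, $u\in\Pi_K$, and finite $J\subseteq N$, there is
$v\in\Pi_K$ whose domain avoids $J$ such that $f[k',v]=f[k,u]$.
\end{itemize}
The first two hold because each involves only finitely many values of $f$. For
(iii), put $g=f[k,u]$. For almost all $m$ we have $m\ge|K|,|J|$, and $g$ is a
minor of $f_m$. Then some $(g,k')$-support of $f_m$ avoids the representatives
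of $J$, and by Lemma~\ref{lem:small} we can choose it of size less than
$M(|A|^{|K|})$. Enumerate it and list the values of the witnessing map on it.
This list is the same for almost all $m$, and so these supports define the
required $v$.

Let $S_K$ be the space of ultrafilters on $\Pi_K$ that contain, for every
finite $J\subseteq N$, the set of maps whose domain avoids $J$. Define a
product on $S_K$ by requiring
\[
\lim_{w\to pq}h(w)=\lim_{u\to p}\,\lim_{v\to q}h(u\cup v)
\]
for all functions $h$ on $\Pi_K$ with finitely many values. We use the
following standard facts~\cite{BBH94,HS12}. The space $S_K$ is compact
Hausdorff and is a monoid, whose identity $1$ is the principal ultrafilter at
the empty map, and $p\mapsto pq$ is continuous for each $q$. Every
$\sigma\colon K\to K'$ induces a continuous monoid homomorphism
$p\mapsto\sigma p$ from $S_K$ to $S_{K'}$. By Ellis's lemma, every non-empty
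closed subsemigroup contains an idempotent. Applied to $S_Kp$, this shows that
for every $p$ there is a $q$ such that $qp$ is idempotent. By the
Galvin--Glazer theorem, every member of an idempotent contains all non-empty
unions of some maps $v_1,\dots,v_L$ with pairwise disjoint domains.

For $a\in A$, $u\in\Pi_A$, and $q\in S_A$, define a continuous map $S_A\to B$
by
\[
\theta_{a,u,q}(p)=\lim_{v\to p}\,\lim_{w\to q}f(a,u\cup v\cup w).
\]
Identify two elements of $S_A$ if all these maps agree on them. This is a
congruence, because
\[
\theta_{a,u,q}(pp')=\theta_{a,u,p'q}(p)=\lim_{v\to p}\theta_{a,u\cup v,q}(p').
\]
Let $Z$ be the quotient monoid, let $\Theta$ be the set of induced maps
$Z\to B$, and put $\theta_a=\theta_{a,\emptyset,1}$.

We claim that every idempotent $e\in S_A$ has class $1$ in $Z$. Fix
$\theta=\theta_{a,u,q}$ and put $h(v)=\lim_{w\to q}f(a,u\cup v\cup w)$. The set
of all $v$ that avoid the domain of $u$ and satisfy $h(v)=\theta(e)$ belongs to
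$e$. So it contains all non-empty unions of some $v_1,\dots,v_L$ with pairwise
disjoint domains. Choose one $w$ that avoids all these domains and attains the
limit defining $h(v)$ for all $2^L$ unions $v$, the empty one included. Then
$D\mapsto h(\bigcup_{i\in D}v_i)$ is a switching function of a function as in
(ii). It takes the value $h(\emptyset)$ at some $D\neq\emptyset$, so
$\theta(e)=h(\emptyset)=\theta(1)$. This proves the claim. It follows that
every element of $Z$ has a left inverse, so $Z$ is a group.

For $p\in S_K$, let $z_p\colon A^K\to Z$ send $x\colon K\to A$ to the class of
$xp$, and put $\Zscr_K=\{z_p\mid p\in S_K\}$. The map $p\mapsto z_p$ is a
monoid homomorphism that sends idempotents to $1$, so $\Zscr_K$ is a group as
well. This map is continuous, which gives (e), and $z_p^\sigma=z_{\sigma p}$
gives (a). We have $z_p\at{k}=f[k,u]$ for $p$-almost all $u$, which gives (b).
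By (iii), some $p'\in S_K$ contains the set $\{v\mid f[k',v]=z_p\at{k}\}$, and
$z'=z_{p'}$ satisfies (c). Finally, since $A^K$ is finite, for
$\theta=\theta_{a,u,q}$ there are $v\in\Pi_K$ and $w\in\Pi_A$ such that
$\theta(z_p(x))=f(a,u\cup(x\circ v)\cup w)$ for all $x$. So (d) follows from
(ii).
\end{proof}

\paragraph*{Moving the Distinguished Variable}
A function \emph{cancels} a pair of its variables if, on the inputs where these
two variables are equal, it does not depend on their common value. The second
step strengthens property (c) so that cancellation is preserved. To this end we
use the group operation to make many copies of each pair, apply (c), and then
look for a set of copies that the new function does not notice.

\begin{lemma}\label{lem:move}
Let $z\in\Zscr_K$ cancel the disjoint ordered pairs of variables
$P_1,\dots,P_n$, and let $k,k'\in K$ lie outside these pairs. Then some
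$z'\in\Zscr_K$ cancels $P_1,\dots,P_n$ and satisfies $z'\at{k'}=z\at{k}$.
\end{lemma}
\begin{proof}
Fix a finite non-empty $\Theta_0\subseteq\Theta$. It suffices to find $z'$ with
$z'\at{k'}=z\at{k}$ such that $\theta\circ z'$ cancels all the pairs for every
$\theta\in\Theta_0$. Indeed, these conditions define a closed subset of
$\Zscr_K$, so by (e) they can then be met for all $\Theta_0$ at once, and
$\Theta$ separates points. Define recursively
\[
M_j=M\bigl(|\Theta_0|\cdot|A|^{1+|K|+2(M_1+\dots+M_{j-1})}\bigr),
\qquad j\in[n].
\]

Write $z=z(y,x)$, where $y\in A^2$ is the value of $P_1$ and $x$ lists the
other variables, and put $z_0(x)=z((x_k,x_k),x)$. Replace $z$ by the function
\[
(y^1,\dots,y^{M_1},x)\mapsto
\Bigl(\,\prod_{l=1}^{M_1}z(y^l,x)\,z_0(x)^{-1}\Bigr)z_0(x),
\]
which has $M_1$ copies of the pair $P_1$. It is built from minors of $z$ by
group operations, and it still cancels $P_2,\dots,P_n$. A factor with trivial
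$y^l$ equals $1$. So if all copies except possibly the $l$th are trivial, then
the value is $z(y^l,x)$. Treat $P_2,\dots,P_n$ in turn in the same way, with
$M_j$ copies of $P_j$. We obtain a function $z^+\in\Zscr_V$ on a larger set $V$
of variables. If for every $j$ we give the value of $P_j$ to one of its copies
and trivial values to the others, then $z^+$ takes the value of $z$. By (c),
choose $\tilde z\in\Zscr_V$ with $\tilde z\at{k'}=z^+\at{k}$.

Given non-empty sets $D_j\subseteq[M_j]$, define a minor $z'\in\Zscr_K$ of
$\tilde z$ as follows. If $P_j$ has the value $(b,b')$, then its copy number
$\min D_j$ receives $(b,b')$, its other copies in $D_j$ receive $(b,b)$, and
its copies outside $D_j$ receive $(x_k,x_k)$. The variables outside the pairs
keep their values. For every choice of the sets $D_j$ we have
$z'\at{k'}=z\at{k}$.

We choose $D_n,D_{n-1},\dots,D_1$ in this order. When choosing $D_j$, the
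copies of $P_{j+1},\dots,P_n$ have already been substituted. Apart from the
copies of $P_j$, there remain at most $|K|+2(M_1+\dots+M_{j-1})$ variables. For
each assignment $x$ to these variables, each $b\in A$, and each
$\theta\in\Theta_0$, consider the switching function of $\theta\circ\tilde z$
on $[M_j]$ whose $l$th switch changes the $l$th copy of $P_j$ from $(x_k,x_k)$
to $(b,b)$. By (d) and Lemma~\ref{lem:return}, there is a non-empty $D_j$ at
which all these functions take the same value as at $\emptyset$.

Now let $\theta\in\Theta_0$ and consider an input of $z'$ in which $P_j$ has
the value $(b,b)$. By the choice of $D_j$, the value of $\theta\circ z'$ stays
the same if all copies of $P_j$ receive $(x_k,x_k)$ instead. So it does not
depend on $b$.
\end{proof}

\begin{lemma}\label{lem:pairfamily}
There is a pair family $c$ such that $c(w\,(b,a),a)=c(w,b)$ for all $w,a,b$.
\end{lemma}
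\begin{proof}
We construct $z_n\in\Zscr_{[2n+1]}$, written $z_n(w,a)$ with $w\in(A^2)^n$, so
that $z_n$ cancels each of the $n$ pairs in $w$. Put
$g_n(w,a)=\theta_a(z_n(w,a))$. This is a polymorphism by (b), and it cancels
the same pairs.

Start with $z_0=1$. Given $z_n$, add a dummy variable and apply
Lemma~\ref{lem:move} to make it the distinguished one. We get a function
$z'(w,b,a)$ that cancels the pairs in $w$ and satisfies
$\theta_a(z'(w,b,a))=g_n(w,b)$. Define
\[
z_{n+1}(w\,(b,b'),a)=z'(w,b,a)\;z'(w,b',a)^{-1}\;z'(w,a,a).
\]
This equals $z'(w,a,a)$ if $b=b'$, and it equals $z'(w,b,a)$ if $b'=a$. Hence
$z_{n+1}$ cancels all $n+1$ pairs, and
\begin{equation}\label{eq:step}
g_{n+1}(w\,(b,b),a)=g_n(w,a),\qquad g_{n+1}(w\,(b,a),a)=g_n(w,b).
\end{equation}

It remains to make the positions of the letters irrelevant. Let
$S=\{s_1<\dots<s_n\}$ be a set of positive integers and let $w$ have length
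$n$. Define $g_S(w,a)=g_{n'}(w',a)$, where $S\subseteq[n']$ and the word $w'$
has the letters of $w$ in the positions from $S$ and trivial letters elsewhere.
By cancellation and the first identity in~\eqref{eq:step}, this depends neither
on the trivial letters used nor on $n'$. Using the letters $(a,a)$ shows that
$g_S$ is a polymorphism. If the $i$th letter of $w$ is trivial, then deleting
it and removing $s_i$ from $S$ preserves the value. Taking $n'=s_n$ in the
second identity gives $g_S(w\,(b,a),a)=g_{S\setminus\{s_n\}}(w,b)$ for $w$ of
length $n-1$. Now, for $w$ of length $n$, put
\[
c(w,a)=\lim_{s_1\to\Wcal}\cdots\lim_{s_n\to\Wcal}g_{\{s_1,\dots,s_n\}}(w,a).
\]
For each $n$, this function coincides with some $g_S$, and the two properties
just noted pass to the limit.
\end{proof}

\paragraph*{From Pairs to Catalan Families}
In the word $(x_1,x_2)(x_3,x_4)\cdots$ a pair family cancels $x_1=x_2$, but it
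need not cancel $x_2=x_3$. The third step adds the missing identities one at a
time. It adapts Moore's argument that simplicial groups satisfy the Kan
extension condition (see~\cite{May67}) to an orbit of a group.

\begin{lemma}\label{lem:catalan}
$\pol(\rel A,\rel B)$ contains a Catalan family.
\end{lemma}
\begin{proof}
Let $c$ be given by Lemma~\ref{lem:pairfamily}. Its syntactic monoid $\Gamma$
is a finite group by Lemma~\ref{lem:syntactic}. It acts on $B^\Gamma$ by
$(\gamma\varphi)(\delta)=\varphi(\delta\gamma)$, and
Lemma~\ref{lem:pairfamily} says that $t(b,a)\varphi_a=\varphi_b$.

Let $G_n$ be the group of functions $A^n\to\Gamma$ generated by the functions
$x\mapsto t(x_i,x_j)$. Let $O_n$ be the set of functions
$x\mapsto\gamma(x)\varphi_{x_1}$ with $\gamma\in G_n$. Then $G_n$ acts
transitively on $O_n$. The groups $G_n$ are closed under minors, and so are the
sets $O_n$, because $\varphi_{x_i}=t(x_i,x_1)\varphi_{x_1}$. Since $G_n$ is
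finite, each $\gamma\in G_n$ is a product of generators, so
$x\mapsto\varphi_{x_1}(\gamma(x))$ is a minor of a polymorphism from $c$. In
other words, $x\mapsto o(x)(1)$ is a polymorphism for every $o\in O_n$. It
therefore suffices to find a Catalan family with $o_n\in O_n$.

Put $\Delta_i=\{x\in A^n\mid x_i=x_{i+1}\}$, and let $\rho_j\colon A^n\to A^n$
replace $x_{j+1}$ by $x_j$. The map $\rho_j$ is a retraction onto $\Delta_j$,
it preserves $x_1$, and it maps $\Delta_i$ into $\Delta_i$ for $i<j$.

\smallskip\noindent
\emph{Claim.} If $o,o'\in O_n$ agree on $\Delta_1\cup\dots\cup\Delta_j$, then
$o'=\gamma o$ for some $\gamma\in G_n$ that equals $1$ on this set.

\smallskip
For $j=0$ this is transitivity. For $j\geq 1$, take by induction a $\gamma$
with $o'=\gamma o$ that equals $1$ on $\Delta_i$ for all $i<j$. Write
$o(x)=g(x)\varphi_{x_1}$ with $g\in G_n$, and put
$h=(g^{-1}\gamma g)\circ\rho_j\in G_n$. For $x\in\Delta_j$ the element
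$\gamma(x)$ fixes $o(x)$, so $(g^{-1}\gamma g)(x)$ fixes $\varphi_{x_1}$. As
$\rho_j$ preserves $x_1$, the element $h(x)$ fixes $\varphi_{x_1}$ for every
$x$. Hence $\gamma'=\gamma gh^{-1}g^{-1}$ also sends $o$ to $o'$. On $\Delta_j$
we have $h=g^{-1}\gamma g$, and so $\gamma'=1$. On $\Delta_i$ with $i<j$ we
have $\gamma=h=1$, and again $\gamma'=1$. This proves the claim.

\smallskip
Put $o_1(x)=\varphi_{x_1}$. Let $n\ge3$ be odd, and suppose that
$o_1,\dots,o_{n-2}$ satisfy the Catalan identities. For $j\in[n-1]$, let
$e_j\in O_n$ apply $o_{n-2}$ to $x$ with the entries $j$ and $j+1$ deleted. For
$i<j$ the functions $e_i$ and $e_j$ agree on $\Delta_i\cap\Delta_j$. Indeed, if
$j=i+1$ then the two deletions give the same tuple, and otherwise both values
equal that of $o_{n-4}$ on $x$ with both pairs deleted.

We need an element of $O_n$ that agrees with $e_j$ on $\Delta_j$ for every $j$.
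Suppose that $o\in O_n$ agrees with $e_i$ on $\Delta_i$ for all $i<j$. For such
$i$ and $x\in\Delta_i$ we have $\rho_j(x)\in\Delta_i\cap\Delta_j$, and so
\[
o(\rho_j(x))=e_i(\rho_j(x))=e_j(\rho_j(x))=e_j(x).
\]
By the claim, $e_j=\gamma\cdot(o\circ\rho_j)$ for some $\gamma\in G_n$ that
equals $1$ on $\Delta_i$ for all $i<j$. Then $\gamma o$ agrees with $e_i$ on
$\Delta_i$ for all $i\le j$. After $n-1$ such steps we obtain $o_n$.
\end{proof}

\paragraph*{Completing the Proofs}

\begin{proof}[Proof of Proposition~\ref{prop:equivalence}]
\textbf{(1)$\implies$(2)} is Lemma~\ref{lem:catalan}, and
\textbf{(2)$\implies$(3)} is Lemma~\ref{lem:sandwich}.

\textbf{(3)$\implies$(1)} Let $h\colon\rel A\to\rel C$ and
$\varphi\colon\rel C\to\rel B$ be homomorphisms. For odd $n$, the function
$c_n(x)=\varphi(h(x_1)h(x_2)^{-1}\cdots h(x_n))$ is a polymorphism. A $j$-ary
minor of some $c_n$ is described by a word of odd length over $[j]$, and
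inserting two equal adjacent letters does not change the minor. Fix $m$. There
are finitely many functions of arity at most $m$, so there is an odd $\ell$
such that all these minors with $j\le m$ are described by words of length
$\ell$. Let $n=(m+1)(\ell+1)+1$, let $g$ be a $j$-ary minor of $c_n$ with
$j\le m$, and let $k\in[j]$. For $0\le s\le m$, write a word for $g$ in the
positions $s(\ell+1)+1,\dots,s(\ell+1)+\ell$ and write $k$ elsewhere. The two
runs of $k$ have even length, so the resulting minor is $g$. This gives $m+1$
disjoint $(g,k)$-supports, and $c_n$ is $m$-spread.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\rel A\to\rel C\to\rel B$, then by Theorem~\ref{thm:FV} we can look for a
homomorphism from the input to $\rel C$ in polynomial time, and compose it with
$\rel C\to\rel B$. If there is no such $\rel C$, then by
Proposition~\ref{prop:equivalence} there is no $m$-spread polymorphism for some
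$m$, and Proposition~\ref{prop:hard} gives NP-hardness. The last assertion is
part of Proposition~\ref{prop:equivalence}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:decidable}]
If some polymorphism computes $\OR_L$, then so does one of arity at most
$(L+1)|A|^2$: identify coordinates that lie in the same set $E_i$, or in none,
and have the same entries in $x$ and in $y$. So a valid $L$ can be computed,
and with it the function $M$. Next, let $f$ be $m$-spread. Choose the supports
required by the definition, of the size given by Lemma~\ref{lem:small}, and
identify all coordinates outside them. The resulting minor has computably
bounded arity. It is $m$-spread, because its minors are minors of $f$ and the
chosen supports survive. So the existence of an $m$-spread polymorphism is
decidable. Now search in parallel for an $m$ without such a polymorphism and
for a structure $\rel C$ as in Theorem~\ref{thm:main}. By
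Proposition~\ref{prop:equivalence}, exactly one search succeeds.
\end{proof}

\appendix

\section{Two Classes of OR-Free Templates}\label{app:sources}

The following two lemmas prove Corollary~\ref{cor:classes}. The first is the
standard Ramsey argument that OR has unbounded degree modulo every integer
(cf.~\cite{BBR94}).

\begin{lemma}
For every $d$ and every finite Abelian group $H$ there is an $L$ such that all
functions $A^K\to H$ of degree at most $d$ are $\OR_L$-free.
\end{lemma}
\begin{proof}
A switching function has the form $h(D)=\sum_{T\subseteq D,\,|T|\le d}a_T$ with
$a_T\in H$. Put $s=d!\,|H|$. If $L$ is large, Ramsey's theorem gives a set
$D\subseteq[L]$ of size $s$ on whose subsets $a_T$ depends only on $|T|$. For
$1\le j\le d$, the number $\binom sj=\frac sj\binom{s-1}{j-1}$ is divisible by
$|H|$. Hence $h(D)=h(\emptyset)$.
\end{proof}

\begin{lemma}\label{lem:functional}
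If $R(\rel A)$ is pairwise connected and $R(\rel B)$ is functional, then
$(\rel A,\rel B)$ is OR-free.
\end{lemma}
\begin{proof}
Let $\rel F$ be the power of $\rel A$ indexed by $A^2$, so that its domain $F$
consists of the maps $A^2\to A$. Let $\alpha,\beta\in F$ be the two
projections, and put $Q=R(\rel F)$ and $q=|Q|$. In a connected bipartite graph,
any two vertices on the same side are joined by walks of every large even
length. It follows that $Q$ is pairwise connected. In particular, each
coordinate of $Q$ takes all values in $F$. Let $\Sigma$ be a set of size $q^q$,
and let $L$ be large in terms of $\rel A$ and $\rel B$.

Consider a switching function $h$ of a polymorphism $f$, given by $x$, $y$, and
$E_1,\dots,E_L$. Let $E_0$ be the set of remaining coordinates. For
$e_0,\dots,e_L\in F$, let $g(e_0,\dots,e_L)$ be the value of $f$ when each
coordinate $p\in E_l$ receives $e_l(x_p,y_p)$. Then $g$ is a polymorphism of
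$(\rel F,\rel B)$, and $h(D)$ is the value of $g$ with $\beta$ in the positions
from $D$ and $\alpha$ elsewhere.

Colour $w\in\Sigma^L$ by the table of the values $g(e,\xi\circ w)$ for all
$e\in F$ and $\xi\colon\Sigma\to F$. The Hales--Jewett theorem gives a
non-empty $D\subseteq[L]$ and a word $w$ on $[L]\setminus D$ whose extensions
that are constant on $D$ have the same colour. Let $G(e,\xi,e')$ be the value
of $g$ with $e$ in position $0$, with $e'$ in the positions from $D$, and with
$\xi(w_l)$ in every other position $l$. Call $\xi$ \emph{inert} if
$G(e,\xi,\cdot)$ is constant for every $e$. By the choice of $D$ and $w$, every
surjective $\xi$ is inert.

We prove the following by induction on $j\geq 0$. If all non-empty fibres of
$\xi$ have size at least $q^j$, and for some $i$ at most $j$ tuples $t\in Q$
have $t_i\notin\im\xi$, then $\xi$ is inert. If $\xi$ is surjective, and in
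particular if $j=0$, there is nothing to prove. Otherwise
$Q'=\{t\in Q\mid t_i\in\im\xi\}$ is a non-empty proper subset of $Q$. Split the
fibres of $\xi$ to obtain a map $\eta\colon\Sigma\to Q'$ whose $i$th component
is $\eta_i=\xi$ and which takes every value in $Q'$ at least $q^{j-1}$ times.
Let $l\ne i$. Some tuple outside $Q'$ has its $l$th entry in $\im\eta_l$, as
otherwise no edge of the bipartite graph for $(i,l)$ would leave the union of
$\im\xi$ and $\im\eta_l$. So at most $j-1$ tuples have their $l$th entry
outside $\im\eta_l$, and $\eta_l$ is inert by induction. Given $e,e',e''\in F$,
choose $t,t',t''\in Q$ with these as their $i$th entries. The tuples
$(G(t_l,\eta_l,t'_l))_l$ and $(G(t_l,\eta_l,t''_l))_l$ belong to $R(\rel B)$
and agree outside position $i$. By functionality, $G(e,\xi,e')=G(e,\xi,e'')$.
This completes the induction.

Taking $j=q$, the constant map $\xi$ with value $\alpha$ is inert. Therefore
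$h(D)=G(\alpha,\xi,\beta)=G(\alpha,\xi,\alpha)=h(\emptyset)$.
\end{proof}

\section{A Non-Abelian Tractable Case}\label{app:example}

Zhuk~\cite{Zhuk25} showed that BLP+AIP fails on cosets over the dihedral group
of order $8$. We check that this also happens within
Corollary~\ref{cor:classes}(2). Realise this group $G$ as the upper
unitriangular $3\times3$ matrices over $\ZZ_2$. Let $R\subseteq G^8$ consist of
the maps $\ZZ_2^3\to G$ whose two superdiagonal entries are affine functions
and whose corner entry has degree at most $2$. This is a subgroup. It is
functional, since each matrix entry sums to zero over $\ZZ_2^3$, and it
projects onto $G^2$ on any two coordinates. Let $T\subseteq G^{G^5}$ be the
coset generated by the five projections $G^5\to G$. Then $\rel G=(G;R,T)$ is a
coset structure, so $\csp(\rel G)$ is tractable, and $(\rel G,\rel G)$
satisfies Corollary~\ref{cor:classes}(2).

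If BLP+AIP solved $\csp(\rel G)$, then by~\cite{BGWZ20} there would be a
$5$-ary polymorphism $f$ that is symmetric within a block of three variables
and within the complementary block of two. Such an $f$ would also exist if
$\rel G\to\rel C\to\rel G$ for a coset structure $\rel C$ over an Abelian
group. Applying $f$ to the five projections shows that $f\in T$, so $f$ is a
group word of total exponent $1$. Take a variable with odd exponent sum and a
second variable in its block, and set the other three to $1$. This gives a
word $w$ that defines a symmetric binary function on $G$.

Let $X$ and $Y$ be the two elementary matrices with a superdiagonal entry equal
to $1$. They are non-commuting involutions, and an automorphism of $G$
exchanges them. As $w(1,X)=w(X,1)=X$, both exponent sums of $w$ are odd. Hence
both superdiagonal entries of $w(X,Y)$ equal $1$, that is,
$w(X,Y)\in\{XY,YX\}$. The automorphism sends $w(X,Y)$ to $w(Y,X)$ and exchanges
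$XY$ and $YX$. So $w(X,Y)\ne w(Y,X)$, a contradiction.

\end{document}
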